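\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,url}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\kb}{{\overline k}}
\newcommand{\Qlb}{{\overline{\Q}_\ell}}
\newcommand{\perf}{{\mathrm{perf}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
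\DeclareMathOperator{\dv}{div}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Recovering affine varieties from the first critical line]{Recovering affine varieties over finite fields from the first critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal affine variety of any dimension $d\ge1$ over a finite field of characteristic $p$. We prove that the perfection of $X$ is determined by the group of unramified characters of $p$-power order, together with the zeros and poles of their $L$-functions in the half-plane $\Re s>d-1$. Every isomorphism of these data comes from geometry. As a consequence, a smooth affine variety over a finite field is determined up to perfection by the maximal metabelian quotient of its fundamental group, with its degree map.
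\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a variety over a finite field $k=\F_q$ of characteristic $p$. (Varieties will be geometrically integral and of positive dimension.) Counting points says rather little about $X$: for a smooth projective curve it gives the isogeny class of the Jacobian, and in higher dimension it cannot even separate varieties assembled from the same pieces. One gets more by weighting the points with a character $\chi$ of $\pi_1(X)$, that is, by forming
\[
L(X,\chi,s)=\prod_{x \text{ closed}}\bigl(1-\chi(\Frob_x)\,q^{-s\deg x}\bigr)^{-1}.
\]
Booher and Voloch ask whether a global field is determined by such $L$-functions, and which extensions are needed \cite[Question 1.1]{BV21}. We take up the question in arbitrary dimension.

\begin{Question}\label{question}
Is a variety over a finite field determined by the $L$-functions of its unramified abelian covers? How much of each $L$-function is needed?
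\end{Question}

A good deal is known about curves.
\begin{itemize}
\item Cornelissen \cite{Cor} and Cornelissen, de Smit, Li, Marcolli and Smit \cite{CDL} recover a curve, and more generally a global field, from the group of all its abelian characters and their $L$-functions. Ramification is allowed at every place.
\item Building on work of Bogomolov, Korotiaev and Tschinkel \cite{BKT} and Zilber \cite{Zil}, Booher and Voloch \cite{BV20} recover a projective curve of genus at least two from the unramified characters of all its constant field extensions. Their conjecture for curves with a modulus \cite[Conjecture 2.4]{BV21} was proved by Castle, Dan-Cohen and Hasson \cite{CDH}.
\item In \cite{BV21} the equation of a plane curve is read off from Artin--Schreier $L$-functions. Here one is told which polynomial in the coordinates defines each cover.
\end{itemize}
Zilber's method has been extended to subvarieties of abelian varieties by Castle and Hasson \cite{CH}. It takes as input the group of points over an algebraically closed field.

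We answer Question~\ref{question} for all normal affine varieties, using no coordinates, no ramification on $X$, and no characters of constant field extensions of $X$. Let $\cX(X)$ be the group of continuous characters $\pi_1(X)\to\C^\times$ of $p$-power order. This group and its $L$-functions depend only on the perfection $X^\perf$, so that is the most we can hope to recover.

\begin{Theorem}\label{thm:intro}
Let $X$ and $X'$ be normal affine varieties over $k$, and let $d=\dim X$. Let $\psi:\cX(X)\to\cX(X')$ be an isomorphism of groups such that, for every $\chi$, the quotient
\[
L(X,\chi,s)/L(X',\psi\chi,s)
\]
has neither zeros nor poles in $\Re s>d-1$. Then $\psi$ is pullback along an isomorphism of schemes $X'^{\,\perf}\to X^\perf$, which is unique up to a power of the absolute Frobenius.
\end{Theorem}

The hypothesis says that corresponding character sums over $\F_{q^n}$ agree up to $O(q^{n(d-1)})$, and the conclusion implies that they agree exactly. Apart from poles at constant characters, all that an $L$-function has in this half-plane are zeros on the first critical line $\Re s=d-\frac12$.

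\begin{Example}
Take $X=\A^d$ with $d\geq 2$. The characters of order $p$ give the classical exponential sums attached to polynomials $f$. When $f$ has degree prime to $p$ and smooth leading form, Deligne's bound $O(q^{nd/2})$ shows that the $L$-function has no zero or pole at all in our half-plane. The information is carried by special characters, such as those given by polynomials in a single function. The automorphism $(x,y)\mapsto(x^p,y)$ of the perfect plane shows that $\psi$ need not come from an isomorphism $X'\to X$.
\end{Example}

The zeros on the first critical line come from $H^1$, so they can be computed from a small quotient of the fundamental group. Write $\pi_1^{\mathrm{met}}(X)$ for the maximal metabelian quotient of the arithmetic fundamental group.

\begin{Theorem}\label{thm:metabelian}
Let $X$ and $X'$ be smooth affine varieties over $k$. If there is an isomorphism of profinite groups $\pi_1^{\mathrm{met}}(X)\simeq\pi_1^{\mathrm{met}}(X')$ commuting with the maps to $\Gal(\kb/k)$, then $X^\perf\simeq X'^{\,\perf}$ as schemes.
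\end{Theorem}

Two steps is the least possible, since the affine spaces of all dimensions have isomorphic abelianized fundamental groups. For comparison, Tamagawa \cite{Tam} recovers affine hyperbolic curves from the whole fundamental group, and Yamaguchi \cite[Theorem 2.7]{Yam} recovers hyperbolic curves not of type $(1,1)$ from the geometrically metabelian quotient of the tame fundamental group.

Both theorems follow from Theorem~\ref{thm:main}, whose proof has three parts. In Section~\ref{sec:curves} we treat curves, obtaining the addition in a local field at infinity from Deligne's formula for the root number of a highly ramified twist. In Section~\ref{sec:pencils} we recognize the characters that come from a given map $X\to C$ to a curve. Gauss sums have many different slopes, this forces cup products to vanish, and a vanishing cup product produces a fibration. In Section~\ref{sec:general} we glue the resulting isomorphisms of curves, using the fact that $f\mapsto f^{1+p^a}$ is quadratic over $\F_p$.

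\begin{Remark}
\begin{enumerate}
\item The plan of recovering a variety through its one-dimensional subfields is borrowed from birational anabelian geometry \cite{BT}. The passage from cup products to fibrations is modelled on the theorem of Castelnuovo and de Franchis, in the form due to Catanese \cite{Cat}.
\item The zeros we use correspond to Frobenius eigenvalues of Albanese varieties of covers of $X$. So Theorem~\ref{thm:intro} is also a counterpart, for affine varieties in characteristic $p$, of Voloch's conjecture on isogeny classes of Prym varieties \cite{Vol}.
\item Like \cite{Cor,CDL,BV20,CDH}, we use infinitely many characters and an identification of character groups. We do not settle the conjecture of Sutherland and Voloch \cite{SV} on Hilbert class field towers, where no identification is given.
\end{enumerate}
\end{Remark}

\section{\texorpdfstring{$L$}{L}-functions and First Cohomology}

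Frobenius will mean geometric Frobenius, and we abbreviate $\chi(\Frob_x)$ to $\chi(x)$. For a field $K$ we write $\cX(K)$ for $\cX(\Spec K)$. If $X$ is normal with function field $K$, then $\cX(X)\subset\cX(K)$. The characters coming from $k$ are called \emph{constant}, and form a subgroup $\cX_0$.

For $X=\Spec R$, Artin--Schreier--Witt theory identifies the $p^n$-torsion of $\cX(X)$ with the cokernel of Frobenius minus one on $W_n(R)$. In particular $\cX(X)$ is countable and divisible, and its $p$-torsion is infinite. For $f\in R$ we let $\chi_f$ be the character with
\[
\chi_f(x)=\exp(2\pi i\Tr_x(f)/p),\qquad \Tr_x(f)=\Tr_{k(x)/\F_p}f(x).
\]
By the Chinese remainder theorem, the functionals $\Tr_x$ are linearly independent over $\F_p$.

\subsection{The Weight One Part}
Choose a prime $\ell\ne p$ and an isomorphism $\C\simeq\Qlb$, and let $\cL_\chi$ be the rank one sheaf attached to $\chi$. We use weights as in \cite{WeilII}. Fix a valuation on $\overline\Q$ above $p$, with $q$ having valuation $1$. The \emph{slope} of a Frobenius eigenvalue, or of a corresponding eigenvector, is the valuation of the eigenvalue.

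Let $K$ be the function field of a variety, $\Omega$ an algebraic closure, $G_K=\Aut(\Omega/K)$ and $\overline G_K=\Aut(\Omega/K\kb)$. A \emph{model} is a smooth projective variety $Z$ over $\kb$ whose function field is identified with a finite extension of $K\kb$ in $\Omega$. It is a \emph{Galois model} if this extension is normal and its automorphism group $\Gamma$ acts biregularly on $Z$. By de Jong's theorem \cite[Theorem 7.3]{dJ}, every finite extension of $K\kb$ lies in the function field of a Galois model. Dominant rational maps of smooth projective varieties induce injections on $H^1$, so we may form the union
\[
\bH=\bigcup_Z H^1(Z,\Qlb)
\]
over all models. The group $G_K$ acts on it.

\begin{Definition}
For $\chi\in\cX(K)$ let $V(K,\chi)=(\bH\otimes\chi)^{\overline G_K}$, viewed as a subspace of $\bH$. Let $E(K,\chi)$ be the multiset of eigenvalues of Frobenius on $V(K,\chi)$.
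\end{Definition}

\begin{Lemma}\label{lem:weightone}
Let $X$ be a variety of dimension $d$ with function field $K$, and let $\chi\in\cX(X)$.
\begin{enumerate}
\item If $X$ is smooth, $V(K,\chi)$ is the weight one part of $H^1(X_\kb,\cL_\chi)$. Frobenius is semisimple on it, and the remaining eigenvalues are $q$ times roots of unity.
\item In $\Re s>d-1$, the zeros of $L(X,\chi^{-1},s)$ are those of $\prod_{\alpha\in E(K,\chi)}(1-\alpha^{-1}q^{d-s})$, and there is a pole if and only if $\chi$ is constant.
\end{enumerate}
In particular $E(K,\chi)$ does not depend on $\ell$.
\end{Lemma}

\begin{proof}
Take a Galois model $Z$ whose function field splits $\chi$. For a small enough smooth open $U\subset X$, the normalization $Z_U$ of $U_\kb$ in $\kb(Z)$ is open in $Z$, and $Z_U\to U_\kb$ is an \'etale $\Gamma$-cover followed by a universal homeomorphism. Thus
\begin{equation}\label{eq:descent}
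H^i(U_\kb,\cL_\chi)=(H^i(Z_U,\Qlb)\otimes\chi)^\Gamma .
\end{equation}
By the Gysin sequence, restricting from a smooth variety to a dense open subset is injective on $H^1$, and the eigenvalues on the cokernel are $q$ times roots of unity. Apply this to $Z_U\subset Z$ and $U\subset X$. Since Galois models are cofinal and $H^1(Z)=H^1(\Alb Z)$, we get (1).

For (2) we may replace $X$ by $U$, as the Euler product over $X\setminus U$ converges absolutely in the half-plane. The group $H^i_c$ has weights at most $i$, and $H_c^{2d}$ is pure of weight $2d$. So only $H^{2d}_c$ and the top weight part of $H_c^{2d-1}$ contribute, and we conclude by Poincar\'e duality.
\end{proof}

Suppose $F$ is the function field of a curve of genus $g$ and $\chi\in\cX(F)$ is nonconstant. Then $\prod_{\alpha\in E(F,\chi)}(1-\alpha q^{-s})$ is the usual $L$-function, with Euler factors at all places where $\chi$ is unramified. Writing $c(\chi)$ for the degree of the conductor, we have
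\begin{equation}\label{eq:gos}
\dim V(F,\chi)=2g-2+c(\chi).
\end{equation}

Our hypotheses give no information about $H^2$. We only need that, for a fixed character, it has finitely many slopes.

\begin{Lemma}\label{lem:cup}
For $\xi\in\cX(K)$ there is a finite set $\Sigma(\xi)\subset\Q$, independent of $\ell$, with the following property. If $\chi_1\chi_2=\xi$ and $e_i\in V(K,\chi_i)$ are eigenvectors the sum of whose slopes is not in $\Sigma(\xi)$, then $e_1\cup e_2=0$ on any Galois model splitting $\chi_1$ and $\chi_2$.
\end{Lemma}

\begin{proof}
Fix a smooth $X$ with function field $K$ and $\xi\in\cX(X)$. Write $L(X,\xi^{-1},s)$ in lowest terms, with denominator $\prod(1-\gamma q^{-s})$. Let $\Sigma(\xi)$ consist of $1$ and the slopes of the $q^d/\gamma$.

Suppose that $e_1\cup e_2$ is nonzero and has slope $\lambda\neq1$. The kernel of $H^2(Z)\to H^2(Z_U)$ is spanned by divisor classes, which have slope $1$. So by \eqref{eq:descent} there is an eigenvalue $\beta$ on $H^2(U_\kb,\cL_\xi)$ of weight two and slope $\lambda$. Then $q^d/\beta$ occurs on $H^{2d-2}_c(U_\kb,\cL_{\xi^{-1}})$. It does not occur on $H_c^{2d-1}$, by duality and Lemma~\ref{lem:weightone}(1). All other odd degree compactly supported cohomology of $U$ and of $X\setminus U$ has weights less than $2d-2$. Hence $q^d/\beta$ is one of the $\gamma$, and $\lambda\in\Sigma(\xi)$.
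\end{proof}

\subsection{Pencils}
A \emph{pencil} of $K$ is a subfield $F$ of transcendence degree one that is algebraically closed in $K$. Then $G_K\to G_F$ is onto, so $\cX(F)\subset\cX(K)$. A \emph{geometric pencil} is an algebraically closed subfield $\Theta\subset\Omega$ of transcendence degree one. We let $\bH(\Theta)\subset\bH$ be the union of the first cohomology groups of the smooth projective curves over $\kb$ with function field in $\Theta$.

\begin{Lemma}\label{lem:distinct}
Let $\Theta_1\ne\Theta_2$ be geometric pencils and $0\ne e_i\in\bH(\Theta_i)$. Then $e_1\cup e_2\ne0$ on any model on which both classes are defined. In particular $\bH(\Theta_1)\cap\bH(\Theta_2)=0$.
\end{Lemma}

\begin{proof}
Say $e_i$ comes from the curve $C_i$. Some smooth alteration of the model maps onto $C_1\times C_2$. Now use the K\"unneth formula and the injectivity of pullback along a surjection of smooth projective varieties. The last statement follows because $e\cup e=0$.
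\end{proof}

\begin{Lemma}\label{lem:pencil}
Let $F$ be a pencil of $K$ with algebraic closure $\overline F\subset\Omega$, and let $\chi\in\cX(K)$.
\begin{enumerate}
\item $V(K,\chi)\cap\bH(\overline F)$ equals $V(F,\chi)$ if $\chi\in\cX(F)$, and is zero otherwise.
\item $V(F,\chi)=V(K,\chi)$ for all $\chi\in\cX(F)$ outside finitely many cosets of $\cX_0$.
\item If $0\neq V(K,\chi)\subset\bH(\Theta)$ for a geometric pencil $\Theta$, then $\Theta\cap K$ is a pencil of $K$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The kernel of $G_K\to G_F$ lies in $\overline G_K$ and acts trivially on $\bH(\overline F)$, which gives (1).

For (2), realize $F\subset K$ by a morphism $\pi:U\to B$ from a smooth variety to a smooth curve. Its geometric generic fiber $U_{\overline F}$ is connected. Shrink $B$ so that $\cL_\chi$ and $R^1\pi_*\Qlb$ are lisse and $\pi_*\Qlb=\Qlb$; this does not change $U_{\overline F}$. We have an exact sequence
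\[
0\to H^1(B_\kb,\cL_\chi)\to H^1(U_\kb,\cL_\chi)\to (H^1(U_{\overline F},\Qlb)\otimes\chi)^{\overline G_F}.
\]
As $H^1(U_{\overline F},\Qlb)$ is finite dimensional, the last term vanishes outside finitely many cosets.

For (3), the subspace $V(K,\chi)$ is stable under $G_K$, so $\Theta$ is too by Lemma~\ref{lem:distinct}. The minimal polynomial over $K$ of a transcendental element of $\Theta$ then has coefficients in $\Theta\cap K$, and one of them is transcendental.
\end{proof}

A ramified character of a curve can become unramified on a variety that maps to the curve. Divisibility takes care of this.

\begin{Lemma}\label{lem:divisible}
Let $X=\Spec R$ be a normal affine variety and $F$ a pencil of its function field. Let $D$ be the maximal divisible subgroup of $\cX(F)\cap\cX(X)$. If $F\cap R=k$, the $p$-torsion of $D$ is finite. Otherwise $C=\Spec(F\cap R)$ is a smooth curve with function field $F$, and $D=\cX(C)$.
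\end{Lemma}

\begin{proof}
Let $\overline C$ be the smooth projective curve with function field $F$, and $X_1$ the normalization of the closure of the graph of $X\dashrightarrow\overline C$. The image $C$ of $X_1$ in $\overline C$ is open. Above each $v\in C$ there is a prime divisor of $X_1$, say with ramification index $e_v$. Since $\cO(X_1)=R$, it follows that $\cO(C)=F\cap R$. A character in $\cX(F)\cap\cX(X)$ is unramified on $X_1$, so its order on the inertia group at $v$ divides $e_v$. Therefore $D\subset\cX(C)\subset\cX(X)$. If $C$ is projective then $\cX(C)$ has finite $p$-torsion, and if $C$ is affine then $\cX(C)$ is divisible.
\end{proof}

When $F\cap R\neq k$ we call $F$ an \emph{affine pencil} of $X$, with \emph{base} $C$. Every nonconstant element of $R$ lies in exactly one affine pencil.

\section{Affine Curves}\label{sec:curves}

Because of Lemma~\ref{lem:pencil}(2), we need a result for curves that allows some exceptional characters.

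\begin{Proposition}\label{prop:curves}
Let $C$ and $C'$ be smooth affine curves over $k$ with function fields $F$ and $F'$. Let $\psi:\cX(C)\to\cX(C')$ be an isomorphism with $\psi(\cX_0)=\cX_0$, such that $E(F,\chi)=E(F',\psi\chi)$ for all $\chi$ outside finitely many cosets of $\cX_0$. Then $\psi$ is induced by a ring isomorphism $\cO(C)\to\cO(C')$.
\end{Proposition}

We keep these hypotheses throughout the section, and mark the objects attached to $C'$ with a prime. Let $G$ be the Pontryagin dual of $\cX(C)$, and define $\mu:G\to G'$ by $(\psi\chi)(\mu g)=\chi(g)$.

\subsection{Matching Places}

\begin{Lemma}\label{lem:places}
There is a degree-preserving bijection $\varphi$ between the closed points of $C$ and $C'$ with $\mu(\Frob_x)=\Frob_{\varphi x}$. Consequently $L(C,\chi,s)=L(C',\psi\chi,s)$, $E(F,\chi)=E(F',\psi\chi)$ and $c(\chi)=c(\psi\chi)$ for every $\chi$.
\end{Lemma}

\begin{proof}
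If $\chi$ is not exceptional, and both $\chi$ and $\psi\chi$ ramify at all places at infinity, then $L(C,\chi,s)=L(C',\psi\chi,s)$. Thus for each $n$
\[
\sum_{x\in C,\ \deg x\mid n}\deg x\cdot\chi(x)^{n/\deg x}=\sum_{y\in C',\ \deg y\mid n}\deg y\cdot(\psi\chi)(y)^{n/\deg y}
\]
for all $\chi$ outside finitely many cosets of subgroups of infinite index. Such cosets have density tending to zero in an increasing sequence of finite subgroups exhausting $\cX(C)$. Both sides are finite linear combinations of characters of $\cX(C)$, so averaging over these subgroups shows that their coefficients agree. Induction on $n$ gives $\varphi$, and hence the equality of all $L$-functions. The rest follows from Lemma~\ref{lem:weightone} and \eqref{eq:gos}, the trivial character giving equality of the genera.
\end{proof}

\begin{Lemma}\label{lem:oneplace}
It suffices to prove Proposition~\ref{prop:curves} when each curve has one place at infinity.
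\end{Lemma}

\begin{proof}
Let $S(\chi)$ be the set of places where $\chi$ ramifies. The sets $S(\chi)$ and $S(\eta)$ are disjoint exactly when $c(\chi\eta)=c(\chi)+c(\eta)$, so $\psi$ preserves disjointness. For each place $v$ at infinity there is an $\eta$ with $S(\eta)=\{v\}$. Hence $S(\chi_1)\subset S(\chi_2)$ exactly when every $S(\eta)$ disjoint from $S(\chi_2)$ is disjoint from $S(\chi_1)$. So $\psi$ preserves inclusions among these sets, and therefore matches the singletons. It follows that $\psi$ maps $\cX(\overline C\setminus v)$ onto $\cX(\overline C{}'\setminus v')$ for some $v'$.

Suppose this restriction is induced by an isomorphism $\sigma$ of curves. As characters separate closed points, $\sigma x=\varphi x$ for $x\in C$. Thus $\sigma$ maps $C$ onto $C'$, and it induces $\psi$ on all of $\cX(C)$ by the Chebotarev density theorem.
\end{proof}

\subsection{Root Numbers and Addition}
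Now let $v$ be the only place at infinity, $\fm$ the maximal ideal in the ring of integers of $F_v$, and $U^n=1+\fm^n$. Class field theory identifies $U^1$ with the inertia subgroup of $G$. The zeta function of $C$ determines $\deg v$, so $\psi$ preserves the conductor exponent $a(\chi)=c(\chi)/\deg v$. Therefore $\mu(U^n)=U'^{\,n}$ for all $n\geq1$.

\begin{Lemma}\label{lem:local}
The restriction of $\mu$ to $U^1$ extends to an isomorphism of valued fields $\sigma:F_v\to F'_{v'}$.
\end{Lemma}

\begin{proof}
Choose a differential $\omega$ of $F$ with $\ord_v\omega=0$, and let $\theta$ be the additive character of $F_v$ given by its residue. Fix $m\ge1$. If $a(\chi)\le2m$, there is a unique $b_\chi\in\fm^{-2m}/\fm^{-m}$ with $\chi(1+x)=\theta(b_\chi x)$ for $x\in\fm^m$. The map $\chi\mapsto b_\chi$ is a surjective homomorphism, and $a(\chi)=2m$ exactly when $b_\chi$ has valuation $-2m$.

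Let $\varepsilon(\chi)=\prod_{\alpha\in E(F,\chi)}(-\alpha)$ be the constant in the functional equation. Up to a factor independent of $\chi$, it is the product of the local constants. If $a(\chi)=2m$ and $a(\eta)\le m$, then twisting by $\eta$ multiplies the local constant at $v$ by $\eta(b_\chi)^{-1}$ \cite[Lemme 4.16]{Del}. The other places are unramified, so
\begin{equation}\label{eq:twist}
\varepsilon(\chi\eta)/\varepsilon(\chi)=\eta(\dv\omega)\,\eta(b_\chi)^{-1}.
\end{equation}

Fix $\chi$ with $a(\chi)=2m$. For $x\in\fm$ choose $\chi_{(x)}$ with $b_{\chi_{(x)}}=b_\chi(1+x)$. As $a(\chi_{(x)}\chi^{-1})<2m$, the ratio $b_{\psi\chi_{(x)}}/b_{\psi\chi}$ lies in $U'^{\,1}/U'^{\,m}$. By Lemma~\ref{lem:places}, $\psi$ preserves $\varepsilon$. Applying \eqref{eq:twist} to $\chi$ and $\chi_{(x)}$ on both curves, we find that $\psi\eta$ takes the value $\eta(1+x)$ on this ratio whenever $a(\eta)\le m$. Thus
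\[
b_{\psi\chi_{(x)}}/b_{\psi\chi}\equiv\mu(1+x)\pmod{\fm'^{\,m}}.
\]
We may take $\chi_{(x+y)}=\chi_{(x)}\chi_{(y)}\chi^{-1}$, and so $\mu(1+x+y)\equiv\mu(1+x)+\mu(1+y)-1$. Since $m$ is arbitrary, $\sigma(x)=\mu(1+x)-1$ is an additive bijection $\fm\to\fm'$. Applying $\mu$ to $(1+x)(1+y)=1+x+y+xy$ shows that it is multiplicative. Extend it to fraction fields.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curves}]
We first show that $\sigma(F)=F'$. For $u\in F\cap U^1$, the reciprocity law and Lemma~\ref{lem:places} give the relation
\begin{equation}\label{eq:reciprocity}
\sigma(u)\prod_{x\in C}\Frob_{\varphi x}^{\ord_xu}=1\quad\text{in }G'.
\end{equation}
Let $N$ be the product of $q^{\deg v}-1$ and the class number of $F'$. The divisor $\varphi(\dv u)$ has degree zero, so $N\varphi(\dv u)=\dv u'$ with $u'\in F'\cap U'^{\,1}$. Then \eqref{eq:reciprocity} gives $\sigma(u)^N=u'\in F'$. The elements $u$ generate $F$, so $\sigma(F)F'$ is algebraic over $F'$. It is also separable, being contained in $F'_{v'}$.

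Let $\tau$ be the composite of $\sigma|_F$ with an $F'$-automorphism of a separable closure of $\sigma(F)F'$. Then $\tau(u)/\sigma(u)$ is an $N$th root of unity for all $u\in F\cap U^1$. Choose $u\ne1$ and put $w=u^N-1\neq0$, so that $\tau(w)=\sigma(w)$. Given $z\in F\cap\fm$, apply this to the elements $1+w^iz$. There is a root of unity $\zeta$ such that
\[
\sigma(w)^i\,(\tau(z)-\zeta\sigma(z))=\zeta-1
\]
for two different $i\geq1$. This forces $\zeta=1$ and $\tau(z)=\sigma(z)$. Hence $\sigma(F)\subset F'$, and equality holds by symmetry.

So $\sigma$ gives an isomorphism of $C$ with $C'$, and \eqref{eq:reciprocity} also holds with $\sigma x$ in place of $\varphi x$. Since the $\Tr_y$ are linearly independent, $\varphi(\dv u)\equiv\sigma(\dv u)\pmod p$. Given $x$, choose two elements of $F\cap U^1$ that have a simple zero at $x$ and whose divisors have no other point in common. The two congruences give $\varphi x=\sigma x$. Therefore $\sigma$ induces $\psi$.
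\end{proof}

\section{Maps to Curves}\label{sec:pencils}

From now on $X=\Spec R$ and $X'=\Spec R'$ are normal affine varieties with function fields $K$ and $K'$.

\begin{Definition}
An isomorphism $\psi:\cX(X)\to\cX(X')$ is \emph{admissible} if $\psi(\cX_0)=\cX_0$ and $E(K,\chi)=E(K',\psi\chi)$ for all $\chi$.
\end{Definition}

\subsection{Recovering Pencils via Gauss Sums}

\begin{Proposition}\label{prop:pencils}
Let $\psi$ be admissible. There is a bijection $F\mapsto F'$ between the affine pencils of $X$ and those of $X'$, and for each $F$ a ring isomorphism $\sigma_F:F\cap R\to F'\cap R'$ which induces $\psi$ on the characters of the base of $F$.
\end{Proposition}

The proof relies on the following form of the Castelnuovo--de Franchis theorem, which is proved in Section~\ref{ss:cdf}.

\begin{Proposition}\label{prop:cdf}
Let $Z$ be a model, and $\Phi$ its Frobenius endomorphism over some finite field of definition. Let $e_1,e_2\in H^1(Z,\Q_\ell)$ be linearly independent eigenvectors of $\Phi$ with $e_1\cup e_2=0$. Then there is a geometric pencil $\Theta$ with $e_1,e_2\in\bH(\Theta)$.
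\end{Proposition}

Fix an admissible $\psi$, an affine pencil $F$ of $X$ with base $C$, and a nonconstant $f\in F\cap R$. For $r\ge1$ let $\chi_{[r]}\in\cX(C)$ be the Artin--Schreier character of $f^{p^r-1}$, and put $\eta_r=\psi\chi_{[r]}$.

On the $f$-line, the eigenvalues of the $p^r$-power Frobenius for this character are the negatives of the Gauss sums of the nontrivial characters of $\F_{p^r}^\times$. By Stickelberger's theorem their valuations are $j/(p-1)$ times that of $p$, where $j$ runs over the base $p$ digit sums of $1,\ldots,p^r-2$. Hence $V(F,\chi_{[r]})$ has at least $r-1$ different slopes, and so does $V(K',\eta_r)$. The same holds for the inverse characters. In particular the $\eta_r$ lie in infinitely many cosets of $\cX_0$, and $c(\chi_{[r]})\to\infty$ by \eqref{eq:gos}.

\begin{Lemma}\label{lem:gauss}
For all large $r$ there is a unique pencil $F_r$ of $K'$ such that $\eta_r\in\cX(F_r)$ and $V(F_r,\eta_r)=V(K',\eta_r)$. Each $\xi\in\psi(\cX(C))$ lies in $\cX(F_r)$ for all large $r$.
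\end{Lemma}

\begin{proof}
The equality of spaces is a matter of dimensions, so it does not depend on $\ell$. Uniqueness follows from Lemma~\ref{lem:distinct}. Fix $\xi=\psi\chi$, and take $r$ so large that
\[
r-1>2\,\#\Sigma(1)+\#\Sigma(\xi)+2
\]
and $V(F,\chi\chi_{[r]}^{-1})\ne0$. By admissibility $V(K',\xi\eta_r^{-1})\ne0$. Choose $\ell$ to split completely in the number field generated by the values and the eigenvalues of $\eta_r$, $\eta_r^{-1}$ and $\xi\eta_r^{-1}$. The three corresponding spaces then have bases of eigenvectors defined over $\Q_\ell$, and we use only such eigenvectors.

Let $e_1,e_2\in V(K',\eta_r)$ be eigenvectors. By the choice of $r$ and Lemma~\ref{lem:cup}, there is an eigenvector $e\in V(K',\eta_r^{-1})$, of slope different from those of $e_1$ and $e_2$, with $e\cup e_1=e\cup e_2=0$. Proposition~\ref{prop:cdf} and Lemma~\ref{lem:distinct} place all three in one $\bH(\Theta)$. As $\Theta$ is determined by $e_1$, we get $V(K',\eta_r)\subset\bH(\Theta)$. By Lemma~\ref{lem:pencil} we may take $F_r=\Theta\cap K'$.

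In the same way, an eigenvector in $V(K',\xi\eta_r^{-1})$ has cup product zero with some eigenvector of different slope in $V(K',\eta_r)$, and so lies in $\bH(\Theta)$. By Lemma~\ref{lem:pencil}(1) we have $\xi\eta_r^{-1}\in\cX(F_r)$, and hence $\xi\in\cX(F_r)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pencils}]
We claim that the $F_r$ take only finitely many values. On any curve over $k$, the nonconstant characters of order $p$ with $V=0$ lie in fewer than $q^2$ cosets of $\cX_0$. Indeed, by \eqref{eq:gos} either the genus is zero and the conductor is twice a rational point, which allows $q^2-1$ cosets, or the genus is one and the character is unramified, which allows at most $p-1$.

Choose $q^2$ indices $r_i$ such that the $F_{r_i}$ exist and the $\eta_{r_i}$ lie in distinct nontrivial cosets. For large $r$, all the $\eta_{r_i}$ lie in $\cX(F_r)$. So for some $i$
\[
0\ne V(F_r,\eta_{r_i})\subset V(K',\eta_{r_i})=V(F_{r_i},\eta_{r_i}),
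\]
and $F_r=F_{r_i}$ by Lemma~\ref{lem:distinct}. This proves the claim.

Let $F'$ be a pencil equal to $F_r$ for infinitely many $r$. Then $\psi(\cX(C))\subset\cX(F')$ by Lemma~\ref{lem:gauss}. This subgroup is divisible with infinite $p$-torsion, so Lemma~\ref{lem:divisible} shows that $F'$ is an affine pencil and that $\psi(\cX(C))\subset\cX(C')$, where $C'$ is its base.

Likewise $\psi^{-1}(\cX(C'))\subset\cX(C'')$ for the base $C''$ of an affine pencil $F''$ of $X$. By Lemma~\ref{lem:pencil}(2), for large $r$ the nonzero space $V(K,\chi_{[r]})$ equals both $V(F,\chi_{[r]})$ and $V(F'',\chi_{[r]})$. Thus $F''=F$ and $\psi(\cX(C))=\cX(C')$. The same argument shows that an affine pencil is determined by the character group of its base, so $F\mapsto F'$ is a bijection. Finally, Lemma~\ref{lem:pencil}(2) shows that $\psi|_{\cX(C)}$ satisfies the hypotheses of Proposition~\ref{prop:curves}, which provides $\sigma_F$.
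\end{proof}

\subsection{Proof of Proposition~\ref{prop:cdf}}\label{ss:cdf}

The classical proof integrates a holomorphic form, which we cannot do. Instead we deform the trivial local system in the direction of $e_1$, as in the work of Green and Lazarsfeld \cite{GL}, until we reach a finite cover. The higher obstructions vanish for reasons of weight, an idea that goes back to Deligne \cite{WeilII}. See \cite{EK} for a general study of the action of Frobenius on such deformations.

It is enough to find $\Theta$ with $e_1\in\bH(\Theta)$. By symmetry $e_2$ then also comes from a geometric pencil, and the two coincide by Lemma~\ref{lem:distinct}. We may assume $d=\dim Z\ge2$. Put $e=e_1$, scaled to be a surjection $\pi_1(Z)\to\Z_\ell$.

\begin{Lemma}\label{lem:deform}
If $\zeta$ is a root of unity of sufficiently large $\ell$-power order, then $H^1(Z,\zeta^e)$ is nonzero, and cup product with $e$ vanishes on it.
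\end{Lemma}

\begin{proof}
Let $\Lambda=\Z_\ell[[t]]$. The cohomology of the rank one $\Lambda$-local system $(1+t)^e$ is computed by a bounded complex $P$ of finite free $\Lambda$-modules, compatibly with change of coefficients. Put $1+t=\exp(u)$, and let $\mathcal E_n$ be the resulting local system with coefficients $\Q_\ell[u]/u^n$.

If $\Phi^*e=\alpha e$, the substitution $u\mapsto u/\alpha$ identifies $\Phi^*\mathcal E_n$ with $\mathcal E_n$. So $\Phi$ acts on the exact sequences
\[
H^1(Z,\mathcal E_{n+1})\to H^1(Z,\mathcal E_n)\to H^2(Z,\Q_\ell)\,u^n,
\]
and the last term has weight $2-n$. We lift $e_2\in H^1(Z,\mathcal E_1)$ step by step, staying in the generalized eigenspace for its eigenvalue, which has weight one. For $n=1$ the obstruction is $\pm e\cup e_2=0$. For $n\ge2$ it vanishes because the weights differ. Thus $e_2$ lifts to $M=H^1(P\otimes_\Lambda\Q_\ell[[u]])$.

The kernel of $u$ on $M$ is the image of $H^0(Z,\Q_\ell)$, and its generator maps to $\pm e\ne0$ in $M/uM\subset H^1(Z,\Q_\ell)$. So this kernel is the whole torsion submodule of $M$. As $e_2$ is not a multiple of $e$, its lift is not torsion, and $H^1(P)$ has positive rank.

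Away from finitely many maximal ideals of the principal ideal domain $\Lambda[1/\ell]$, the cohomology of $P$ is free and commutes with base change. If $t=\zeta-1$ avoids these ideals, then $H^1(Z,\zeta^e)\ne0$, and every class lifts to first order in $t$. The obstruction to such a lift is cup product with $e$, up to a nonzero scalar.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cdf}]
Let $Y\to Z$ be the cyclic \'etale cover defined by $e$ modulo $\ell^n$, with $n$ large. Let $B$ be a quotient of $\Alb Y$ whose $H^1$ is the sum of the $H^1(Z,\zeta^e)$ over primitive $\ell^n$th roots of unity. Let $b:Y\to B$ be the induced map, and $D$ the pullback of a very ample divisor class on $B$. The class of $D$ is a sum of products of elements of $H^1(B)$. So Lemma~\ref{lem:deform} shows that $b$ is nonconstant and that $e\cup D=0$.

Let $H$ be ample on $Y$. The one-cycle $D\cdot H^{d-2}$ defines a homomorphism from the Picard variety of $Y$ to $\Alb Y$, which on Tate modules is cup product with the cycle. Let $B_1$ be the dual of the largest abelian subvariety of its kernel. We get a map $b_1:Y\to B_1$ such that $b_1^*H^1(B_1)$ is the kernel of cup product with $D\cdot H^{d-2}$. This space contains $e$. Embed $B_1$ in projective space and let $D_1$ be the pullback of the hyperplane class. Then
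\[
D_1\cdot D\cdot H^{d-2}=0.
\]
Hence $b$ is constant on each component of each effective divisor in the class $D_1$.

Let $h$ be a ratio of linear forms that is nonconstant on $b_1(Y)$. Then $b$ is constant on the components of the fibers of $h\circ b_1$, so the function field of $b(Y)$ is algebraic over $\kb(h\circ b_1)$. Its algebraic closure $\Theta$ is therefore a geometric pencil, and contains every $h\circ b_1$. So $b_1(Y)$ is a curve with function field in $\Theta$, and $e\in\bH(\Theta)$.
\end{proof}

\section{General Affine Varieties}\label{sec:general}

\begin{Theorem}\label{thm:main}
Every admissible isomorphism $\psi:\cX(X)\to\cX(X')$ is induced by a ring isomorphism $R^\perf\to R'^{\,\perf}$, which is unique up to a power of Frobenius.
\end{Theorem}

For nonconstant $f\in R$, put $f'=\sigma_F(f)$, where $F$ is the pencil containing $f$. By Proposition~\ref{prop:pencils}, $f\mapsto f'$ is a bijection $R\setminus k\to R'\setminus k$, and
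\begin{equation}\label{eq:compatible}
\psi\chi_{P(f)}=\chi_{P(f')}\quad\text{for all }P\in\F_p[t].
\end{equation}
We must show that this bijection becomes a ring homomorphism once each $f'$ is adjusted by a power of Frobenius. In this section degrees of points and of algebraic elements are taken over $\F_p$.

\subsection{Recovering Points}

\begin{Lemma}\label{lem:points}
Let $y$ be a closed point of $X'$ of degree $r\ge3$. There is a closed point $x$ of $X$ of degree $r$ such that, for every nonconstant $f$ with $f'(y)$ of degree $r$, the elements $f(x)$ and $f'(y)$ have the same minimal polynomial over $\F_p$.
\end{Lemma}

\begin{proof}
Define $\lambda:R\to\F_p$ by $(\psi\chi_f)(y)=\exp(2\pi i\lambda(f)/p)$. It is additive and invariant under Frobenius, so it extends to $R^\perf$. By \eqref{eq:compatible} we have $\lambda(P(f))=\Tr_y(P(f'))$. It follows that for every $h\in R^\perf$ the function $a\mapsto\lambda(h^{1+p^a})$ on $\Z$ has period $r$. (For constant $h$ this holds because $k\subset k(y)$.)

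Fix $f,g\in R$ and put $b_j=\lambda(fg^{p^j})$. Taking $h$ to be $f+g^{p^c}$, $f$ and $g^{p^c}$ and subtracting, we see that $b_{c+a}+b_{c-a}$ has period $r$ in $a$, for every $c\in\Z$. With $\Delta_j=b_{j+r}-b_j$, this says
\[
\Delta_{c+a}=\Delta_{c-a-r}.
\]
Replacing $(c,a)$ by $(c+1,a+1)$ shows that $\Delta$ has period $2$. Therefore
\[
b_{2pr}-b_0=\sum_{i=0}^{2p-1}\Delta_{ir}=p(\Delta_0+\Delta_r)=0.
\]
So $\lambda$ vanishes on the ideal generated by all $g^{p^{2pr}}-g$. The quotient of $R$ by this ideal is a finite product of finite fields. As $\lambda$ is invariant under Frobenius, we obtain $\lambda=\sum c_i\Tr_{x_i}$, with distinct closed points $x_i$ and $c_i\in\F_p^\times$.

For $\beta$ algebraic over $\F_p$, let $T_\beta$ be the functional $P\mapsto\Tr_{\F_p(\beta)/\F_p}P(\beta)$ on $\F_p[t]$. These functionals are linearly independent as $\beta$ runs over conjugacy classes. For nonconstant $f$ we have
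\begin{equation}\label{eq:traces}
\sum_i c_i\,\frac{\deg x_i}{\deg f(x_i)}\,T_{f(x_i)}=\frac{r}{\deg f'(y)}\,T_{f'(y)}.
\end{equation}
Choosing $f'(y)$ of degree $r$ shows that some point, say $x_1$, has degree at least $r$. Suppose there is a second point $x_2$. There are at least two irreducible monic polynomials of each degree $\geq3$, so we can choose $f$ with $f(x_1)$ and $f(x_2)$ nonzero nonconjugate generators of the residue fields, and $f(x_i)=0$ for $i>2$. The left side of \eqref{eq:traces} then involves at least two of the $T_\beta$, which is impossible. So $x=x_1$ is the only point. Taking $f(x)$ to generate $k(x)$ gives $\deg x=r$, and \eqref{eq:traces} gives the remaining assertion.
\end{proof}

\subsection{Recovering the Ring}
Write $a\sim b$ if $b=a^{p^i}$ for some $i\in\Z$.

\begin{Lemma}\label{lem:count}
Let $f_1,\ldots,f_n$ be nonconstant elements generating $R$ as an $\F_p$-algebra. There is a ring homomorphism $\rho:R\to R'$ with $\rho(f_j)\sim f_j'$ for all $j$.
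\end{Lemma}

\begin{proof}
Embed $X'$ in affine space and let $d=\dim X'$. Let $r$ tend to infinity through multiples of $[k:\F_p]$. By the Lang--Weil estimate, $X'$ has $(1+o(1))p^{rd}$ points over $\F_{p^r}$. By B\'ezout's theorem, a polynomial of degree $D$ which is nonzero on $X'$ vanishes at $O(Dp^{r(d-1)})$ of them. Applying this to $f_j'^{\,p^i}-f_j'$ with $1\le i\le r/2$, we see that at all but $o(p^{rd})$ points $y$, every $f_j'(y)$ has degree $r$.

For such a $y$, Lemma~\ref{lem:points} gives $i_1,\ldots,i_n\in\Z/r$ for which $f_j\mapsto f'_j(y)^{p^{i_j}}$ defines a homomorphism $R\to\F_{p^r}$. We may add a constant to all the $i_j$. Since $n$ points of $\Z/r$ leave a gap of length at least $r/n$, we may assume $0\le i_j\le r-r/n$. For large $r$, a single tuple $(i_j)$ serves for at least $p^{rd}/2r^n$ points.

Let $Q$ be one of finitely many generators of the ideal of relations among the $f_j$ over $\F_p$. The function $Q(f_1'^{\,p^{i_1}},\ldots,f_n'^{\,p^{i_n}})$ vanishes at all these points. If it were nonzero it would have only $O(p^{rd-r/n})$ zeros. So for large $r$ it is zero for each $Q$, and we may put $\rho(f_j)=f_j'^{\,p^{i_j}}$.
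\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We start with an observation about two ring homomorphisms $\rho_1,\rho_2$ to a perfect field. Suppose that $\rho_1\sim\rho_2$ at $f$, $g$ and $fg$, and that $\rho_1(f)$ and $\rho_1(g)$ are multiplicatively independent. Then the three powers of Frobenius are the same.

Moreover, given finitely many nonconstant elements of $R$, or of $F\cap R$, the same ring contains an element multiplicatively independent of each of them. Indeed, for nonconstant $f$ the elements $P(f)$, with $P\in\F_p[t]$ monic irreducible, are pairwise independent. Together these remarks give:
\begin{enumerate}
\item[$(*)$] If two injective homomorphisms from $R$, or from $F\cap R$, to a perfect field satisfy $\rho_1(f)\sim\rho_2(f)$ for all nonconstant $f$, then they differ by a power of Frobenius.
\end{enumerate}

Choose nonconstant generators $f_1,\ldots,f_n$ of $R$, and $f_0$ multiplicatively independent of each. Then $f'_0$ is multiplicatively independent of each $f_j'$: a relation would put them in one pencil, and would be carried back by $\sigma_F^{-1}$. Let $\rho$ be given by Lemma~\ref{lem:count} for the set consisting of $f_0$, the $f_j$ and the $f_0f_j$. For any nonconstant $g\in R$, apply the lemma again with $g$ added to this set. By the observation, the new homomorphism differs from $\rho$ by a power of Frobenius. Hence $\rho(g)\sim g'$ for all nonconstant $g$.

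It follows that $\rho$ is injective. Its extension $R^\perf\to R'^{\,\perf}$ is surjective, because every nonconstant element of $R'$ is some $g'$. By $(*)$, the restriction of $\rho$ to $F\cap R$ differs from $\sigma_F$ by a power of Frobenius, which acts trivially on characters. So $\rho$ induces $\psi$ on the characters of the base of every affine pencil. These generate $\cX(X)$, since a Witt vector of finite length is a sum of vectors with one nonzero component. Thus $\rho$ induces $\psi$.

For uniqueness, let $\tau$ be an automorphism of $R^\perf$ acting trivially on $\cX(X)$. Let $f\in R$ be nonconstant, and choose $g\in R$ with $g\sim\tau(f)$. Then $\Tr_x(P(f))=\Tr_x(P(g))$ for all $x$ and $P$. So at almost all points of $X(\F_{p^r})$, one of the functions $f-g^{p^i}$ and $g-f^{p^i}$ with $0\le i\le r/2$ vanishes. The count in Lemma~\ref{lem:count} shows that one of them is identically zero. Hence $\tau(f)\sim f$, and $\tau$ is a power of Frobenius by $(*)$.
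\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
The rightmost pole of the zeta function of a variety is at its dimension, so the trivial character gives $\dim X'=d$. Applying Lemma~\ref{lem:weightone}(2) to both varieties shows that $\psi$ is admissible. Now use Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metabelian}]
The given isomorphism induces $\psi:\cX(X)\to\cX(X')$ with $\psi(\cX_0)=\cX_0$. Let $N$ be the closed commutator subgroup of $\pi_1(X)$. It lies in $\pi_1(X_\kb)$, and every character $\chi$ is trivial on it. A $1$-cocycle of $\pi_1(X_\kb)$ with values in $\chi$ therefore restricts to a homomorphism on $N$, and so vanishes on $[N,N]$. Hence, as Frobenius modules,
\[
H^1(X_\kb,\cL_\chi)=H^1\bigl(\ker(\pi_1^{\mathrm{met}}(X)\to\Gal(\kb/k)),\,\chi\bigr),
\]
and likewise for $X'$. By Lemma~\ref{lem:weightone}(1), $\psi$ is admissible, and Theorem~\ref{thm:main} applies.
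\end{proof}

\begin{Remark}
Some hypothesis such as affineness is needed. The surface $\PP^1\times\PP^1$ and the blowup of $\PP^2$ at a rational point have the same zeta function, and neither has a nonconstant character. We do not know whether characters of order $p$ already suffice in Theorem~\ref{thm:intro}. Characters of higher order are used in Lemmas~\ref{lem:divisible} and~\ref{lem:local}.
\end{Remark}

\begin{thebibliography}{CDL+19}

\bibitem[BKT10]{BKT} F. Bogomolov, M. Korotiaev and Yu. Tschinkel, \emph{A Torelli theorem for curves over finite fields}, Pure Appl. Math. Q. \textbf{6} (2010), 245--294.

\bibitem[BT08]{BT} F. Bogomolov and Yu. Tschinkel, \emph{Reconstruction of function fields}, Geom. Funct. Anal. \textbf{18} (2008), 400--462.

\bibitem[BV20]{BV20} J. Booher and J. F. Voloch, \emph{Recovering algebraic curves from $L$-functions of Hilbert class fields}, Res. Number Theory \textbf{6} (2020), Art. 43.

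\bibitem[BV21]{BV21} J. Booher and J. F. Voloch, \emph{Recovering affine curves over finite fields from $L$-functions}, Pacific J. Math. \textbf{314} (2021), 1--28.

\bibitem[CDH26]{CDH} B. Castle, I. Dan-Cohen and A. Hasson, \emph{A curve and its abstract generalized Jacobian}, preprint, arXiv:2605.09155.

\bibitem[CH25]{CH} B. Castle and A. Hasson, \emph{Reconstructing abelian varieties via model theory}, preprint, 2025.

\bibitem[Cat91]{Cat} F. Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. \textbf{104} (1991), 263--289.

\bibitem[Cor13]{Cor} G. Cornelissen, \emph{Curves, dynamical systems, and weighted point counting}, Proc. Natl. Acad. Sci. USA \textbf{110} (2013), 9669--9673.

\bibitem[CDL+19]{CDL} G. Cornelissen, B. de Smit, X. Li, M. Marcolli and H. Smit, \emph{Characterization of global fields by Dirichlet $L$-series}, Res. Number Theory \textbf{5} (2019), Art. 7.

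\bibitem[dJ96]{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[Del73]{Del} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Modular functions of one variable II, Lecture Notes in Math. 349, Springer, 1973, 501--597.

\bibitem[Del80]{WeilII} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem[EK21]{EK} H. Esnault and M. Kerz, \emph{\'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic}, Selecta Math. \textbf{27} (2021), Art. 58.

\bibitem[GL91]{GL} M. Green and R. Lazarsfeld, \emph{Higher obstructions to deforming cohomology groups of line bundles}, J. Amer. Math. Soc. \textbf{4} (1991), 87--103.

\bibitem[SV19]{SV} A. V. Sutherland and J. F. Voloch, \emph{Maps between curves and arithmetic obstructions}, Contemp. Math. \textbf{722} (2019), 167--175.

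\bibitem[Tam97]{Tam} A. Tamagawa, \emph{The Grothendieck conjecture for affine curves}, Compositio Math. \textbf{109} (1997), 135--194.

\bibitem[Vol26]{Vol} J. F. Voloch, \emph{Recovering curves from isogeny classes of Prym varieties}, preprint, arXiv:2609.32065.

\bibitem[Yam26]{Yam} N. Yamaguchi, \emph{Metabelian geometry of hyperbolic curves I}, preprint, arXiv:2612.06709.

\bibitem[Zil14]{Zil} B. Zilber, \emph{A curve and its abstract Jacobian}, Int. Math. Res. Not. (2014), no. 5, 1425--1439.

\end{thebibliography}

\end{document}
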